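\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bD{\mathbb{D}}
\newcommand\cR{\mathcal{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Navier--Stokes equations with growing velocity]
{Global weak solutions of the Navier--Stokes equations with growing
initial velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct global suitable weak solutions of the Navier--Stokes
equations in $\bR^3$ whose velocity may grow almost linearly at
infinity. The initial velocity is locally square integrable, its mean
oscillation on unit balls vanishes at infinity, and its mean
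oscillation on balls of radius $r$ is $O(r/\log r)$. No smallness is
assumed, and the solution obeys the same oscillation bound at all
times. The rate is optimal: with $r/(\log r)^{\mu}$, $\mu<1$, in its
place, even local solvability fails. Existence rests on a local energy
estimate which does not involve the size of the velocity.
\end{abstract}

\maketitle

\section{Introduction}

We study the Cauchy problem
\begin{equation}\label{NS}
u_t+\Div(u\otimes u)+\nabla p=\Delta u,\qquad \Div u=0,\qquad
u(0,\cdot)=u_0
\end{equation}
in $(0,\infty)\times\bR^3$ for initial velocities which are unbounded
at infinity.

Informally, our assumptions restrict only the mean square oscillation
$[u_0]_{x,r}$ of $u_0$ on the balls $B_r(x)$, $r\ge1$. In the
borderline case they read
\begin{equation}\label{intro}
[u_0]_{x,r}\le \frac{Ar}{\log(2+r)},\qquad
\lim_{|x|\to\infty}[u_0]_{x,1}=0,
\end{equation}
with an arbitrary constant $A$. They hold, for instance, if
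$|\nabla u_0(x)|\le A/\log(2+|x|)$. In particular, $u_0$ may grow like
$|x|^{\alpha}$ for any $\alpha<1$.

In Theorem \ref{thm exist} we show that \eqref{intro} implies the
existence of a global suitable weak solution such that
\begin{equation}\label{intro2}
[u(t)]_{x,r}\le \frac{N(T)\,r}{\log(2+r)},\qquad t\le T,\quad r\ge1 .
\end{equation}
Slower rates, such as $r^\alpha$, are preserved too. For local
existence the second condition in \eqref{intro} is not needed. Theorem
\ref{thm sharp} shows that both statements become false if the
logarithm is raised to a power less than one.

We now describe earlier work on large data of infinite energy. Leray's
theorem \cite{Le} was extended by Lemari\'e-Rieusset \cite{LR} (see
also \cite{KS}). He obtained local solutions for uniformly locally
square integrable data, $u_0\in L^2_{\rm uloc}$, and global ones for
$u_0\in E^2$, which means that $\int_{B_1(x)}|u_0|^2\to0$ as
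$|x|\to\infty$. Maremonti and Shimizu \cite{MS} treated bounded data
with gradient in $L^q$, $3<q<\infty$.

The result closest to ours is that of Kwon and Tsai \cite{KT}. They
proved global existence for $u_0\in E^2+L^3_{\rm uloc}$ whose
oscillation on unit balls tends to zero at infinity. Such data satisfy
\eqref{intro}, but they cannot grow.

In \cite{BT}, \cite{FL}, \cite{BKT}, and \cite{BCT} global solutions
are constructed in several classes, in all of which
$\int_{B_R}|u_0|^2=o(R^2)$. Some of these data are large on a sparse
set, but they decay on average. A local theory which covers both
uniformly local and weighted data is given in \cite{BKO}. To our
knowledge, apart from perturbations of explicit flows such as linear
ones, the known global theorems for suitable weak solutions in $\bR^3$
require the mean of $|u_0|^2$ over $B_R$ to stay bounded.

Growing data have been studied for short times or in two dimensions.
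Perturbations of linear fields are considered in \cite{HS}. Growth
slower than $|x|^{1/2}$ is allowed in the local theory of \cite{MT} and
in the global theory of \cite{CK} for the planar Euler equations. The
exponent $1/2$ is the one at which the usual integral for $\nabla p$
ceases to converge. Chae and Wolf \cite{CW} went beyond it for the
Euler equations, locally in time, for Lipschitz data in a generalized
Campanato space.

There are two obstacles to the local energy method when the velocity
grows. The flux of energy into a fixed ball is proportional to the size
of $u$, and $\nabla p$ is defined only up to a function of time. Both
disappear in a frame which moves with the mollified velocity. Cut-off
functions carried along an integral curve of the drift were used by
Krylov and Priola \cite{KP} to make Schauder estimates independent of
the size of the drift. For \eqref{NS}, frames attached to the mollified
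flow were used by Vasseur \cite{Va} to estimate higher derivatives of
finite energy solutions. We use such frames at all scales $r\ge1$ at
once. The scales are coupled through the Hessian of the pressure, and a
cancellation makes this coupling essentially linear. This is why the
borderline rate in \eqref{intro} causes no blow-up. To pass from local
to global existence we use Calder\'on's splitting \cite{Ca} at a
positive time, as in \cite{LR}.

Section \ref{sec main} contains the statements and the proof of Theorem
\ref{thm sharp}. Section \ref{sec aux} collects the estimates in moving
frames and a truncation lemma. Theorems \ref{thm apriori} and
\ref{thm exist} are proved in Section \ref{sec proof}.

\section{Main results}\label{sec main}

Let $\bD=\{1,2,4,\dots\}$ and $B_r=B_r(0)$. We write $(f)_{x,r}$ for
the mean of $f$ over $B_r(x)$ and set
$$
|f|_{x,r}=\big((|f|^2)_{x,r}\big)^{1/2},\qquad
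[f]_{x,r}=|f-(f)_{x,r}|_{x,r}=\min_c|f-c|_{x,r}.
$$
For a positive function $g$ on $[1,\infty)$ put
$$
[f]_g=\sup_{x\in\bR^3,\ r\ge1}\frac{[f]_{x,r}}{r\,g(r)} .
$$

\begin{hypothesis}\label{Hg}
(i) The function $g$ is nonincreasing, and $r^{1-\kappa}g(r)$ is
nondecreasing for some $\kappa\in(0,1)$.

(ii) There is a constant $K$ such that
$\sum_{s\in\bD}g(sr)^2\le Kg(r)$ for all $r\ge1$.
\end{hypothesis}

\begin{hypothesis}\label{Hu}
The field $u_0\in L^2_{\rm loc}(\bR^3)$ is divergence free and
$[u_0]_g\le1$.
\end{hypothesis}

The constant $1$ is only a normalization, since multiplying $g$ by a
constant multiplies $K$ by the same constant. Hypothesis \ref{Hg}
holds for $g(r)=r^{\alpha-1}$, $0<\alpha<1$. The function
$$
g_\mu(r)=(2+2\mu+\log r)^{-\mu},\qquad \mu>0,
$$
satisfies (i) with $\kappa=1/2$, and it satisfies (ii) if $\mu\ge1$.

Condition (ii) implies that $g(1)\le K$ and $g(r)\to0$ as
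$r\to\infty$. Condition (i) implies that $g(2r)\ge g(r)/2$, so that
restricting $r$ to $\bD$ changes $[f]_g$ by a bounded factor. It also
gives $sg(s)\le(s/r)^\kappa rg(r)$ for $s\le r$, and hence
\begin{equation}\label{geom}
\sum_{s\in\bD,\ s\le r}sg(s)\le N(\kappa)\,rg(r).
\end{equation}
By comparing means over successively doubled balls we deduce from (i)
that, if $B_r(x)\subset B_R(z)$ and $r\ge1$, then
\begin{equation}\label{nested}
|f-(f)_{z,R}|_{x,r}+|f-(f)_{x,r}|_{z,R}\le N(\kappa)[f]_g\,Rg(R).
\end{equation}
A chain of overlapping unit balls gives, for $r\ge1$,
\begin{equation}\label{chain}
|f-(f)_{x,1}|_{x,r}\le Nr\sup_{z\in B_{2r}(x)}[f]_{z,1}.
\end{equation}
We fix a radial $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and
$\chi=1$ on $B_1$, and set $\chi_r(x)=\chi(x/r)$.

A pair $(u,p)$ is a \emph{suitable weak solution} on $[0,T)$ if, for
all $S<T$ and $R<\infty$,

(a) $u\in L^\infty(0,S;L^2(B_R))\cap L^2(0,S;H^1(B_R))$,
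$p\in L^{3/2}((0,S)\times B_R)$, and the equations in \eqref{NS} hold
in the sense of distributions;

(b) $t\mapsto u(t)$ is weakly continuous in $L^2(B_R)$, and
$u(t)\to u_0$ strongly in $L^2(B_R)$ as $t\downarrow0$;

(c) in the sense of distributions
$$
\partial_t|u|^2+\Div\big((|u|^2+2p)u\big)-\Delta|u|^2+2|\nabla u|^2\le0 .
$$

Let $\cR F=\partial_i\partial_j(-\Delta)^{-1}F^{ij}$. By a \emph{Leray
solution} we mean a suitable weak solution on $[0,\infty)$ such that
$u_0\in L^2$, $p=\cR(u\otimes u)$, and
\begin{equation}\label{energy}
\|u(t)\|_2^2+2\int_{t_1}^t\|\nabla u\|_2^2\,d\tau\le\|u(t_1)\|_2^2,
\qquad t\ge t_1,
\end{equation}
for $t_1=0$ and for almost all $t_1>0$. Every divergence free
$u_0\in L^2$ generates a Leray solution (see \cite{Le}, \cite{CKN},
\cite{LR}).

We begin with an a priori estimate. Its constants depend neither on the
energy nor on the size of the velocity.

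\begin{theorem}\label{thm apriori}
Assume Hypotheses \ref{Hg} and \ref{Hu}, let $u_0\in L^2$, and let $u$
be a Leray solution. Then:

(i) There are $T_0>0$ and $N$, depending only on $\kappa$ and $K$, such
that $[u(t)]_g\le N$ for $t\le T_0$.

(ii) For each $T<\infty$ there are $\gamma_0>0$ and $N$, depending only
on $T$, $\kappa$, and $K$, such that $g(1)\le\gamma_0$ implies
$[u(t)]_g\le N$ for $t\le T$.
\end{theorem}

From it we derive the existence theorem.

\begin{theorem}\label{thm exist}
Assume Hypotheses \ref{Hg} and \ref{Hu}. Then:

(i) There is a suitable weak solution on $[0,T_1)$ with
$[u(t)]_g\le N$, where $T_1>0$ and $N$ depend only on $\kappa$ and $K$.

(ii) If, in addition,
\begin{equation}\label{decay}
\lim_{|x|\to\infty}[u_0]_{x,1}=0,
\end{equation}
then there is a suitable weak solution on $[0,\infty)$ such that
$$
\sup_{t\le T}\,[u(t)]_g<\infty,\qquad
\lim_{R\to\infty}\|\nabla u\|_{L^\infty((t_0,T)\times(\bR^3\setminus
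B_R))}=0
$$
whenever $0<t_0<T<\infty$.
\end{theorem}

\begin{remark}
The bound on $[u(t)]_g$ plays the role of a condition at infinity.
Every gradient $u=\nabla h(t,x)$ of a smooth function harmonic in $x$
solves \eqref{NS}, but $[u(t)]_g<\infty$ leaves only those which do not
depend on $x$. These correspond to accelerated frames, under which our
class is invariant. We make no claim of uniqueness.
\end{remark}

\begin{remark}
Any $u_0\in L^2_{\rm uloc}$ has $[u_0]_g<\infty$ for $g(r)=r^{-1/2}$.
In \cite{KT} the oscillation is measured in $L^1$. For
$u_0\in E^2+L^3_{\rm uloc}$ its decay implies \eqref{decay} by
interpolation. We do not settle global existence for arbitrary
$u_0\in L^2_{\rm uloc}$, nor under the decay of the $L^1$ oscillation
alone.
\end{remark}

Theorem \ref{thm exist} applies to $g_\mu$ when $\mu\ge1$. The last
result shows that this range cannot be enlarged.

\begin{theorem}\label{thm sharp}
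Let $0<\mu<1$ and $g=g_\mu$. There is a smooth divergence free $u_0$,
with $[u_0]_g<\infty$ and $\nabla u_0(x)\to0$ as $|x|\to\infty$, which
does not generate a suitable weak solution with bounded $[u(t)]_g$ on
any time interval.
\end{theorem}

Proof. Let $w=\partial_1\partial_2|x|^{-1}$. Choose a divergence free
$U\in C_0^\infty(\{1<|x|<2\})$ such that
$$
Q:=\int U\otimes U:\nabla^2w\,dx\ne0 .
$$
For example, if $U=\lambda^{-1}\curl(\vartheta\sin(\lambda x_3)e_2)$,
then $Q\to\frac12\int\vartheta^2\partial_1^2w\,dx$ as
$\lambda\to\infty$, and this is not zero for a suitable cut-off
function $\vartheta$. Put
$$
u_0(x)=\sum_{k\ge0}(-1)^kg(2^k)2^kU(2^{-k}x).
$$
We have $|\nabla u_0(x)|\le Ng(1+|x|)$ and $|u_0|\le Nrg(r)$ on
$B_{3r}$. We use the first bound on balls $B_r(x)$ with $|x|\ge2r$ and
the second on the others, and find that $[u_0]_g<\infty$.

Suppose that a solution with $[u(t)]_g\le N$ exists for $0\le t\le T$.
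Below, $N$ may depend on it. By (a) and \eqref{nested},
\begin{equation}\label{growth}
|u(t)|_{0,R}\le NRg(R),\qquad R\ge1 .
\end{equation}
For each divergence free $\Psi\in C_0^\infty$,
\begin{equation}\label{weak}
\int(u(t)-u_0)\cdot\Psi\,dx
=\int_0^t\!\!\int(u\cdot\Delta\Psi+u\otimes u:\nabla\Psi)\,dx\,d\tau .
\end{equation}
We shall estimate in two ways the quantities
$$
I_j(t)=\int_{4^j<|x|<4^{j+1}}u\otimes u:\nabla^2w\,dx .
$$

Since $w$ is harmonic and homogeneous of degree $-3$, we have
$\curl(x\times\nabla w)=2\nabla w$. Let $2r=4^J$, $R=4^{2J}$, and
$$
\Psi=\tfrac12\curl\big((\chi_R-\chi_r)\,x\times\nabla w\big).
$$
Then $|\nabla^k\Psi|\le N|x|^{-4-k}$, and $\Psi=\nabla w$ for
$2r\le|x|\le R$. Because $u$ and $u_0$ are divergence free, on the left
of \eqref{weak} we may replace $\Psi$ by
$\Psi-\nabla((\chi_R-\chi_r)w)$. This field and $\Delta\Psi$ are
supported in the annuli $r\le|x|\le2r$ and $R\le|x|\le2R$. By
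\eqref{growth}, these annuli contribute at most $Ng(r)$ to each term of
\eqref{weak}. Therefore
\begin{equation}\label{upper}
\Big|\int_0^T\sum_{j=J}^{2J-1}I_j(t)\,dt\Big|\le NJ^{-\mu}.
\end{equation}

On the other hand, we claim that
\begin{equation}\label{claim}
I_j(t)/g(4^j)^2\to2Q\quad\text{uniformly for }t\in[0,T].
\end{equation}
Take any $t_j\in[0,T]$, and set $R_j=4^j$ and
$$
v_j(y)=\frac{u(t_j,R_jy)}{R_jg(R_j)},\qquad
U_j(y)=\frac{u_0(R_jy)}{R_jg(R_j)} .
$$
Since $g(sR_j)/g(R_j)\to1$ for each $s>0$, the fields $U_j$ converge in
$L^2_{\rm loc}$ to
$U_\infty(y)=\sum_{k\in\mathbb Z}(-1)^k2^kU(2^{-k}y)$, and
$$
\limsup_{j\to\infty}\big(|v_j|_{0,s}+\sup_y\,[v_j]_{y,s}\big)\le Ns,
\qquad s>0 .
$$
Comparing $v_j$ with its mollification at a small scale $s$, we see
that $\{v_j\}$ is precompact in $L^2_{\rm loc}$. Let $v$ be a limit
point. By \eqref{weak} and \eqref{growth},
$$
\int(v_j-U_j)\cdot\psi\,dy=O\big(R_j^{-2}+g(R_j)\big)\to0
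$$
for each divergence free $\psi\in C_0^\infty$. Hence $v-U_\infty$ has
zero curl and zero divergence, so it is harmonic. As
$|v-U_\infty|_{0,s}\le Ns$ for all $s>0$, we get $v=U_\infty+Sy$ with a
constant matrix $S$. Along the corresponding subsequence the ratio in
\eqref{claim} tends to
$$
\int_{1<|y|<4}(U_\infty+Sy)\otimes(U_\infty+Sy):\nabla^2w\,dy .
$$
By scaling, the term quadratic in $U_\infty$ equals $2Q$, and the mixed
terms over $1<|y|<2$ and $2<|y|<4$ cancel each other. The term
quadratic in $S$ vanishes, because on each sphere the entries of
$\nabla^2w$ are spherical harmonics of degree four. This proves
\eqref{claim}.

By \eqref{claim}, the left-hand side of \eqref{upper} is at least a
positive multiple of $J^{1-2\mu}$ for large $J$. This contradicts
\eqref{upper}, since $\mu<1$. \qed

\section{Estimates in frames moving with the mollified velocity}
\label{sec aux}

Take a nonnegative radial $\eta\in C_0^\infty(B_1)$ of integral one,
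put $\eta_r=r^{-3}\eta(\cdot/r)$, and let
$$
\varphi=\eta_{1/2}*\eta_{1/4}*\eta_{1/8}*\cdots,\qquad
\varphi_r=r^{-3}\varphi(\cdot/r),\qquad f^{(r)}=f*\varphi_r .
$$
The function $\varphi$ is smooth, radial, and supported in
$\bar B_1$. It has been chosen so that $f^{(2r)}=\eta_r*f^{(r)}$.
Clearly,
\begin{equation}\label{moll}
|f-f^{(r)}(x)|_{x,r}+r|\nabla f^{(r)}(x)|+r^2|\nabla^2f^{(r)}(x)|
\le N[f]_{x,r}.
\end{equation}
The first lemma gives converse estimates. From now on $s$ and $\sigma$
range over $\bD$, and $\ell$ over affine functions.

\begin{lemma}\label{lem osc}
Let $e(f)=\sup_z|f-f^{(1)}(z)|_{z,1}$. For $r\in\bD$,
\begin{align}
[f]_{x,r}&\le Ne(f)+N\sum_{s\le r}s\|\nabla f^{(s)}\|_\infty,
\label{osc1}\\
\min_\ell|f-\ell|_{x,r}&\le N\sup_z\,[f]_{z,1}
+N\sum_{s\le r}s^2\|\nabla^2f^{(s)}\|_\infty .\label{osc2}
\end{align}
\end{lemma}

Proof. Write $f=(f-f^{(1)})+\sum_{s<r}(f^{(s)}-f^{(2s)})+f^{(r)}$. On
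each unit ball,
$$
|f-f^{(1)}|_{z,1}\le e(f)+\|\nabla f^{(1)}\|_\infty
\le N\sup_{z'}\,[f]_{z',1}.
$$
The difference $f^{(s)}-\eta_s*f^{(s)}$ is bounded by
$s\|\nabla f^{(s)}\|_\infty$. Since $\eta$ is even, it is also bounded
by $s^2\|\nabla^2f^{(s)}\|_\infty$. To $f^{(r)}$ we apply Taylor's
formula. \qed

\medskip
Next we estimate the part of the pressure which is produced far away.

\begin{lemma}\label{lem press}
Let $u\in L^2\cap L^3$ be divergence free, $p=\cR(u\otimes u)$, and
$x,c\in\bR^3$. Set
$$
v=u(x+\cdot)-c,\qquad p_s=\cR(\chi_s\,v\otimes v),\qquad
h_s=p(x+\cdot)-p_s,
$$
$$
m_\sigma=|v|_{0,4\sigma},\qquad
\beta_\sigma=\min_\ell|v-\ell|_{0,4\sigma}.
$$
Then $h_s$ is harmonic in $B_s$, and in $B_{s/2}$ we have
\begin{equation}\label{crude}
|\nabla^kh_s|\le N\sum_{\sigma\ge s}\sigma^{-k}m_\sigma^2,\qquad k=2,3,
\end{equation}
\begin{equation}\label{fine}
|\nabla^2h_s|\le N\sum_{\sigma\ge s}
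\big(\sigma^{-2}m_\sigma\beta_\sigma+s\sigma^{-3}m_\sigma^2\big).
\end{equation}
\end{lemma}

Proof. Subtracting a constant from $u$ does not change
$\partial_i\partial_j(u^iu^j)$, so $h_s$ is harmonic in $B_s$. By the
Calder\'on--Zygmund inequality, the mean of $|h_\sigma|^{3/2}$ over
$B_\sigma$ stays bounded as $\sigma\to\infty$. Hence
$\nabla^kh_\sigma\to0$ locally uniformly. With
$\Gamma_{ij}=\partial_i\partial_j(4\pi|z|)^{-1}$ we obtain, for
$y\in B_{s/2}$,
$$
\nabla^kh_s(y)=\sum_{\sigma\ge s}\int\nabla^k\Gamma_{ij}(y-z)\,
(\chi_{2\sigma}-\chi_\sigma)v^iv^j(z)\,dz .
$$
The integrand is supported in $\sigma\le|z|\le4\sigma$, and
\eqref{crude} follows.

Now let $k=2$. Replacing $y$ by $0$ changes the term of index $\sigma$
by at most $Ns\sigma^{-3}m_\sigma^2$. On spheres about the origin,
$\nabla^2\Gamma_{ij}$ is a spherical harmonic of degree four, and so is
orthogonal to polynomials of degree two. Since $\chi$ is radial, for
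$y=0$ we may replace $v\otimes v$ by $v\otimes v-\ell\otimes\ell$.
Taking for $\ell$ the orthogonal projection of $v$ onto the affine
functions in $L^2(B_{4\sigma})$, we get \eqref{fine}. \qed

\medskip
Let $(u,p)$ be a Leray solution. By the equation and the bound on
$\|u(t)\|_2$, the field $u^{(r)}$ and its spatial derivatives are
bounded and Lipschitz in $(t,x)$. A solution of $X'=u^{(r)}(t,X)$ on
$[0,\infty)$ will be called an \emph{$r$-trajectory}. Exactly one
passes through each point $(t,x)$, and $X'$ is Lipschitz. Given an
$r$-trajectory, set
\begin{equation}\label{frame}
v(t,y)=u(t,X(t)+y)-X'(t),\qquad q(t,y)=p(t,X(t)+y)+X''(t)\cdot y .
\end{equation}
The pair $(v,q)$ is again a suitable weak solution. Indeed, by the
momentum equation, the left-hand sides of (c) for $(u,p)$ and for
$(v,q)$ differ only by the change of variables. For almost every $t$ we
have $u(t)\in L^2\cap L^3$, and we use the notation of Lemma
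\ref{lem press} with $x=X(t)$ and $c=X'(t)$. For a $1$-trajectory we
put
$$
a(t)=\|v(t)\|_{L^2(B_8)},\qquad H(t)=\sup_{B_2}|\nabla^2h_4(t)| .
$$

\begin{lemma}\label{lem energy}
Along each $1$-trajectory, for all $t\ge0$,
$$
\int_{B_1}|v(t)|^2\,dy+\int_0^t\!\!\int_{B_1}|\nabla v|^2\,dy\,d\tau
\le a(0)^2+N\int_0^t(a^2+a^6+aH)\,d\tau,
$$
where $N$ is an absolute constant.
\end{lemma}

Proof. We have $\int v\varphi\,dy=0$ for all $t$, so the equation gives
$$
\int\varphi\nabla q\,dy=\int\big(v\Delta\varphi+v\,(v\cdot\nabla\varphi)
\big)\,dy .
$$
For $s\ge4$ the function $q-p_s$ is harmonic in $B_s$ and has the same
Hessian as $h_s$. By the mean value property and the boundedness of
$\nabla^3\Delta^{-1}\varphi$,
\begin{equation}\label{grad}
|\nabla(q-p_s)(t,0)|\le N\|v\|_{L^2(B_{2s})}+N\|v\|^2_{L^2(B_{2s})}.
\end{equation}
Thus, after subtracting a function of $t$ from $q$,
\begin{equation}\label{q}
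|q-p_4|\le N(a+a^2+H)\quad\text{in }B_2 .
\end{equation}

Let $D=\int\chi^6|\nabla v|^2dy$ and $Y=\|\chi^3v\|_6$, so that
$Y\le N(D^{1/2}+a)$. By (b) and (c),
$$
\int\chi^6|v(t)|^2dy+2\int_0^tD\,d\tau\le a(0)^2
+\int_0^t\!\!\int\big(|v|^2\Delta\chi^6
+(|v|^2+2q)\,v\cdot\nabla\chi^6\big)\,dy\,d\tau .
$$
H\"older's inequality gives $\|\chi^2|v|^2\|_{6/5}\le a^{3/2}Y^{1/2}$.
Furthermore,
$$
|\chi^2p_4-\cR(\chi^2v\otimes v)|(y)\le
N\int_{B_8}|y-z|^{-2}|v(z)|^2\,dz,
$$
and the norm of the right-hand side in $L^{6/5}(B_2)$ is at most
$Na^2$. By the boundedness of $\cR$ in $L^{6/5}$ and Young's
inequality,
$$
\int(|v|^2+2|p_4|)|v||\nabla\chi^6|\,dy
\le N(a^{3/2}Y^{1/2}+a^2)Y\le D+N(a^2+a^6).
$$
By \eqref{q}, the remaining terms are at most $N(a^2+a^3+aH)$. \qed

\medskip
We shall use the $\varepsilon$-regularity theorem of \cite{CKN} in the
following form (see \cite{Li} and \cite[Lemma 2.2]{ESS}). There are
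absolute constants $\varepsilon_*>0$ and $N$ such that a suitable weak
solution in $(-1,0)\times B_1$ with
$\iint(|v|^3+|q|^{3/2})\le\varepsilon_*$ satisfies $|\nabla^2v|\le N$
in $(-1/4,0)\times B_{1/2}$.

\begin{lemma}\label{lem reg}
For $0<t_0\le T$ there are $\delta_0>0$ and $N$, depending only on
$t_0$ and $T$, with the following property. If $t\in[t_0,T]$, and
$a+H\le\delta\le\delta_0$ almost everywhere on $(0,t)$ along a
$1$-trajectory $X$, then $u(t)$ is of class $C^1$ near $X(t)$ and
$|\nabla u(t,X(t))|\le N\delta^{2/7}$.
\end{lemma}

Proof. By weak continuity, $a\le\delta$ on $[0,t]$. Lemma
\ref{lem energy} and Sobolev's inequality give
$\int_0^t\int_{B_1}|v|^3\le N\delta^3$. By \eqref{q}, in $B_{1/2}$ the
pressure $q$ differs from $\cR(1_{B_1}v\otimes v)$ by at most
$N\delta$. Hence $\int_0^t\int_{B_{1/2}}|q|^{3/2}\le N\delta^{3/2}$.

For small $\delta_0$ the $\varepsilon$-regularity theorem applies in
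the cylinder of radius $\frac12\min(1,\sqrt{t_0})$ with top at
$(t,0)$. It bounds $\nabla^2v(t)$ in a ball of fixed radius. In that
ball we use the interpolation inequality
$$
\|\nabla v\|_\infty\le N\|v\|_2^{2/7}\|\nabla^2v\|_\infty^{5/7}
+N\|v\|_2 .
$$
This gives the assertion. \qed

\medskip
The last two lemmas truncate the majorant and the velocity. In both,
Hypothesis \ref{Hg} is assumed.

\begin{lemma}\label{lem min}
For $\varepsilon>0$ the function $\min(g,\varepsilon)$ satisfies
Hypothesis \ref{Hg} with the constants $\kappa$ and $5K$. In
particular, $\sum_s\min(g(s),\varepsilon)^2\le5K\varepsilon$.
\end{lemma}

Proof. Only (ii) needs to be checked, and only when
$g(r)\ge\varepsilon$. For $\lambda>0$, at most $2K/\lambda$ values of
$s$ satisfy $\lambda\le g(sr)<2\lambda$. This is seen by applying (ii)
at the first of them. Summing over $\lambda\in\varepsilon\bD$, we find
that at most $4K/\varepsilon$ values satisfy $g(sr)\ge\varepsilon$.
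They contribute at most $4K\varepsilon$ to the sum, and by (ii) the
others contribute at most $K\varepsilon$. \qed

\begin{lemma}\label{lem trunc}
Let $f$ be divergence free, $[f]_g\le1$, and $4\le\rho\in\bD$. Put
$z=f-(f)_{0,2\rho}$, and let $\Pi_\rho f$ be the Leray projection of
$\chi_\rho z$. Then, with $N=N(\kappa)$:

(i) $\|\Pi_\rho f\|_2\le N\rho^{5/2}g(\rho)$ and $[\Pi_\rho f]_g\le N$;

(ii) $[\Pi_\rho f-\chi_\rho(x)f]_{x,1}\le Ng(\rho)$ for each fixed $x$;

(iii) if $|\nabla f|\le\lambda$ outside $B_{\rho/2}$, then
$|\nabla(f-\Pi_\rho f)|\le N(\lambda+g(\rho))$ in $\bR^3$.
\end{lemma}

Proof. The $L^2$ bound is immediate, and it yields
$[\Pi_\rho f]_{x,r}\le Nrg(r)$ for $r\ge\rho$. If $1\le r\le\rho$ and
$B_r(x)$ meets $B_{2\rho}$, then $|z|_{x,r}\le N\rho g(\rho)$ by
\eqref{nested}. Hence
\begin{equation}\label{freeze}
|\chi_\rho z-\chi_\rho(x)z|_{x,r}\le Nrg(\rho),\qquad 1\le r\le\rho .
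\end{equation}

We have $\Pi_\rho f=\chi_\rho z-b$, where $b=\nabla\Delta^{-1}d$ and
$d=z\cdot\nabla\chi_\rho$. The same argument gives
$[d]_{x,s}\le Nsg(s)/\rho$ for $s\le\rho$, and
$|d|_{x,s}\le Ng(\rho)\min(1,(\rho/s)^{3/2})$ for all $s$. By
\eqref{geom},
$$
\sum_s\big([d]_{x,s}+s^{-1}|d|_{x,s}\big)\le Ng(\rho).
$$
To estimate $\nabla b$ in $B_1(x)$, split $d$ into its restrictions to
$B_2(x)$ and to the annuli $B_{2s}(x)\setminus B_s(x)$, $s\ge2$. The
first contributes at most $N|d|_{x,2}$ in $L^2$. The kernel of
$\nabla^2\Delta^{-1}$ has zero mean on spheres, so an annulus
contributes at most $N([d]_{x,2s}+s^{-1}|d|_{x,2s})$ pointwise. Thus
\begin{equation}\label{b}
|\nabla b|_{x,1}\le Ng(\rho),\qquad x\in\bR^3 .
\end{equation}
By Poincar\'e's inequality, $[b]_{x,r}\le Nrg(\rho)$ for $r\ge1$.
Together with \eqref{freeze} this proves (i) and (ii).

In case (iii), $|z|\le\lambda+N\rho g(\rho)$ on the support of
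$\nabla\chi_\rho$. Therefore the gradients of $(1-\chi_\rho)z$ and of
$d$ are bounded by $N(\lambda+g(\rho))$. The same bound for $\nabla b$
follows from \eqref{b} and the interior gradient estimate for the
equation $\Delta b=\nabla d$. Finally, $f-\Pi_\rho f$ differs from
$(1-\chi_\rho)z+b$ by a constant. \qed

\section{Proof of the main results}\label{sec proof}

{\bf Proof of Theorem \ref{thm apriori}}. Fix $T<\infty$ and let
$t\le T$. In this proof $N$ depends only on $T$, $\kappa$, and $K$. Put
$$
\gamma=g(1)\le K,\qquad M(t)=1+\sup_{\tau\le t}\,[u(\tau)]_g .
$$
The function $M$ is nondecreasing. It is bounded because $u$ has finite
energy and $rg(r)\ge\gamma$.

Let $r\in\bD$, and let $X$ be an $r$-trajectory. By \eqref{nested} and
\eqref{moll}, the field $v$ from \eqref{frame} satisfies
\begin{equation}\label{v}
|v|_{0,\sigma}\le NM\sigma g(\sigma),\qquad \sigma\ge r .
\end{equation}
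Mollify the equation and use the mean value property of $h_{4r}$. For
$k=1,2$ and almost all $t$ we get
$$
\frac{d}{dt}\big[\nabla^ku^{(r)}(t,X(t))\big]
=F_k-\nabla^{k+1}h_{4r}(t,0),
$$
$$
F_k=\big(\nabla^k\varphi_r*(\Delta v-\Div(v\otimes v)-\nabla p_{4r})
\big)(0).
$$
We move all derivatives and the operator $\cR$ onto $\varphi_r$. Then
\eqref{v} and $g(r)\le\gamma$ give
\begin{equation}\label{F}
|F_k|\le Nr^{1-k}g(r)\,(Mr^{-2}+\gamma M^2).
\end{equation}

First let $k=2$. By \eqref{crude} and \eqref{v},
$|\nabla^3h_{4r}(t,0)|\le Nr^{-1}g(r)\gamma M^2$. We integrate along
the trajectories, use \eqref{moll} at time zero, and obtain
$$
r\|\nabla^2u^{(r)}(t)\|_\infty\le Ng(r)\,(1+\gamma M^2+Mr^{-2}).
$$
Now \eqref{osc2} and \eqref{geom} yield
$$
\beta_\sigma\le N\gamma M+N\sigma g(\sigma)(1+\gamma M^2).
$$
Every power of $M$ on the right is accompanied by a factor $\gamma$.
Insert this bound and \eqref{v} into \eqref{fine}, and use Hypothesis
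\ref{Hg}\,(ii). In $B_{2r}$ we find
\begin{equation}\label{Hess}
\begin{split}
|\nabla^2h_{4r}|&\le N\sum_{\sigma\ge4r}\Big(M(1+\gamma M^2)g(\sigma)^2
+\frac r\sigma\,\gamma M^2g(\sigma)\Big)\\
&\le Ng(r)\,(M+\gamma M^3).
\end{split}
\end{equation}

Next let $k=1$. By \eqref{F} and \eqref{Hess},
\begin{equation}\label{first}
\|\nabla u^{(r)}(t)\|_\infty\le
Ng(r)\Big(1+\int_0^t(M+\gamma M^3)\,d\tau\Big).
\end{equation}
For $r=1$ we also have $a(0)\le N\gamma$, $a\le N\gamma M$, and
$H\le N\gamma(M+\gamma M^3)$. Hence Lemma \ref{lem energy} gives
\begin{equation}\label{unit}
e(u(t))^2\le N\gamma^2\Big(1+\int_0^t(M^2+\gamma M^6)\,d\tau\Big).
\end{equation}
We substitute \eqref{first} and \eqref{unit} into \eqref{osc1}, and use
\eqref{geom} and the Cauchy--Schwarz inequality. The result is
$$
M(t)^2\le m(t):=N_1+N_1\int_0^t(M^2+\gamma M^6)\,d\tau,
\qquad N_1=N_1(T,\kappa,K).
$$
The function $m$ is Lipschitz, $m(0)=N_1$, and
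$m'\le N_1(m+\gamma m^3)$.

With $T=1$ and $\gamma\le K$, this proves (i). As long as
$\gamma m^2\le1$, we have $m\le N_1e^{2N_1T}$. Therefore (ii) holds
with $\gamma_0=(2N_1e^{2N_1T})^{-2}$. \qed

\medskip
For global existence we need two more facts. The first says that the
solution becomes regular far from the origin. The second says that data
with small gradient remain regular for a long time. Hypothesis \ref{Hg}
remains in force.

\begin{lemma}\label{lem far}
Let $u^n$ be Leray solutions such that
$$
\sup_n\,\sup_{t\le T}\,[u^n(t)]_g<\infty,\qquad
\lim_{R\to\infty}\sup_n\sup_{|x|\ge R}[u^n(0)]_{x,1}=0 .
$$
Let $Z^n$ be the $1$-trajectory of $u^n$ which starts at the origin,
and let $t_0\in(0,T)$. Then $\nabla u^n(t,x)\to0$ as
$|x-Z^n(t)|\to\infty$, uniformly in $n$ and in $t\in[t_0,T]$.
\end{lemma}

Proof. By \eqref{moll}, the fields $(u^n)^{(1)}$ are uniformly
Lipschitz in $x$. Hence on $[0,T]$ the distance between two
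$1$-trajectories changes at most by a fixed factor. Introduce the
bounded nondecreasing function
$$
\Lambda(t)=\lim_{R\to\infty}\sup\big\{[u^n(\tau)]_{x,1}:\ n,\ \tau\le t,\
|x-Z^n(\tau)|\ge R\big\}.
$$

Take any indices $n_k$ and any $1$-trajectories $X_k$ of $u^{n_k}$ with
$|X_k(0)|\to\infty$. Let $v_k$, $a_k$, and $H_k$ correspond to them. We
have $|v_k|_{0,4\sigma}\le N\sigma g(\sigma)$ by \eqref{nested}. By
\eqref{chain}, for each fixed $\sigma$,
$$
\limsup_{k\to\infty}\,\sup_{\tau\le t}|v_k(\tau)|_{0,4\sigma}
\le N\sigma\Lambda(t).
$$
Therefore \eqref{crude}, dominated convergence, and Lemma \ref{lem min}
give
\begin{equation}\label{aH}
\limsup_{k\to\infty}\|a_k+H_k\|_{L^\infty(0,t)}
\le N\Lambda(t)+N\sum_\sigma\min(g(\sigma),\Lambda(t))^2
\le N\Lambda(t).
\end{equation}
Moreover, $a_k(0)\to0$. By Lemma \ref{lem energy} and Fatou's lemma,
$$
\limsup_{k\to\infty}\,\sup_{\tau\le t}\,[u^{n_k}(\tau)]^2_{X_k(\tau),1}
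\le N\int_0^t\Lambda^2\,d\tau .
$$
The sequences are arbitrary, so
$\Lambda(t)^2\le N\int_0^t\Lambda^2d\tau$, and $\Lambda\equiv0$. The
assertion now follows from \eqref{aH} and Lemma \ref{lem reg}. \qed

\begin{lemma}\label{lem small}
For each $T\ge1$ there are $\varepsilon>0$ and $N$, depending only on
$T$ and $g$, such that every Leray solution $V$ with $[V(0)]_g\le1$ and
$\|\nabla V(0)\|_\infty\le\varepsilon$ satisfies
$$
\|\nabla V(t)\|_\infty\le Nt^{-5/7},\qquad 0<t\le T .
$$
\end{lemma}

Proof. Let $\varepsilon\le g(1)$. Put $G(r)=\min(g(r),\varepsilon)$ for
$r\ge1$ and $G(r)=\varepsilon$ for $r<1$. Then
$[V(0)]_{x,r}\le rG(r)$ for all $r>0$. For $\lambda\in(0,1]$ define
$$
V_\lambda(t,x)=\lambda V(\lambda^2t,\lambda x),\qquad
G_\lambda(r)=\lambda^2G(\lambda r).
$$
The field $V_\lambda$ is a Leray solution, $[V_\lambda(0)]_{G_\lambda}\le1$,
and $G_\lambda(1)=\lambda^2\varepsilon$.

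The function $G_\lambda$ satisfies Hypothesis \ref{Hg} with $\kappa$
and $6K$. If $\lambda r\ge1$, condition (ii) follows from Lemma
\ref{lem min}. Otherwise $\lambda sr<1$ for at most
$1+\log_2(1/\lambda)\le\lambda^{-2}$ values of $s$, and
$$
\sum_sG_\lambda(sr)^2\le\lambda^2\varepsilon^2+5K\lambda^4\varepsilon
\le6KG_\lambda(r).
$$

For small $\varepsilon$, Theorem \ref{thm apriori}\,(ii) gives
$[V_\lambda(t)]_{G_\lambda}\le N$ on $[0,T]$. By \eqref{nested} and
\eqref{crude}, $a+H\le N\lambda^2\varepsilon$ along every
$1$-trajectory of $V_\lambda$. Here $N$ depends only on $T$, $\kappa$,
and $K$. After decreasing $\varepsilon$, we conclude from Lemma
\ref{lem reg} that
$$
\|\nabla V_\lambda(t)\|_\infty\le N\lambda^{4/7},\qquad 1\le t\le T .
$$
The choice $\lambda=1$ proves the assertion for times in $[1,T]$. The
choice $t=1$ proves it at time $\lambda^2$. \qed

\medskip
{\bf Proof of Theorem \ref{thm exist}}. For $n\ge2$ let $u^n$ be a
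Leray solution with initial value $u_0^n=\Pi_{2^n}u_0$, and let $Z^n$
be its $1$-trajectory starting at the origin. By Lemma
\ref{lem trunc}\,(i), $[u_0^n]_g\le N(\kappa)$. Theorem
\ref{thm apriori}\,(i), applied to a multiple of $g$, shows that
\begin{equation}\label{unif}
\sup_n\,\sup_{t\le T}\,[u^n(t)]_g<\infty
\end{equation}
for $T=T_1$. Both $T_1$ and the bound depend only on $\kappa$ and $K$.

\emph{Step 1.} Assume \eqref{decay}. We show that \eqref{unif} then
holds for every $T\ge1$. By Lemma \ref{lem trunc}\,(ii),
$$
[u_0^n]_{x,1}\le[u_0]_{x,1}+Ng(2^n).
$$
Since $g(2^n)\to0$ and each $u_0^n$ is in $L^2$, the initial values
satisfy the condition of Lemma \ref{lem far}.

Choose $t_1\in(0,T_1)$ such that \eqref{energy} holds from $t_1$ for
all $u^n$. For the rest of this step translate $u^n$ so that
$Z^n(t_1)=0$. Put
$$
V_0^n=u^n(t_1)-\Pi_\rho u^n(t_1)\in L^2 .
$$
By Lemma \ref{lem trunc}\,(i), $[V_0^n]_g\le N_2$ with $N_2$
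independent of $n$ and $\rho$. By Lemma \ref{lem far} on $[0,T_1]$ and
Lemma \ref{lem trunc}\,(iii), $\|\nabla V_0^n\|_\infty\to0$ as
$\rho\to\infty$, uniformly in $n$. Fix $\rho$ so large that Lemma
\ref{lem small} applies, with $N_2g$ in place of $g$, to Leray
solutions $V^n$ issuing from $V_0^n$ at time $t_1$. Then
$$
\|\nabla V^n(t)\|_\infty\le N(t-t_1)^{-5/7},\qquad t_1<t\le t_1+T,
$$
with $N$ independent of $n$.

Since $\|V\|_\infty\le N\|V\|_2^{2/5}\|\nabla V\|_\infty^{3/5}$, each
$V^n$ lies in Serrin's class $L^2_tL^\infty_x$. Hence the weak--strong
inequality (see \cite{Se}, \cite{LR}) holds for $W^n=u^n-V^n$:
$$
\|W^n(t)\|_2^2\le\|W^n(t_1)\|_2^2
-2\int_{t_1}^t\!\int(W^n\cdot\nabla V^n)\cdot W^n\,dx\,d\tau .
$$
By Lemma \ref{lem trunc}\,(i),
$\|W^n(t_1)\|_2\le N\rho^{5/2}g(\rho)$. Gronwall's inequality now
bounds $\|W^n(t)\|_2$, and hence $[W^n(t)]_g$, on $[t_1,t_1+T]$
uniformly in $n$. The seminorms $[V^n(t)]_g$ are uniformly bounded as
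well, as was shown in the proof of Lemma \ref{lem small} with
$\lambda=1$. This proves \eqref{unif}.

\emph{Step 2.} We pass to the limit on an interval $[0,T]$ on which
\eqref{unif} holds. Define $(v^n,q^n)$ by \eqref{frame} with $X=Z^n$,
and normalize the pressure by $\int q^n\varphi\,dy=0$. All bounds below
depend on $R$ and $T$ but not on $n$.

By \eqref{nested}, $v^n$ is bounded in $L^\infty(0,T;L^2(B_R))$. By
\eqref{nested} and \eqref{crude}, $a$ and $H$ are bounded along all
$1$-trajectories. The flows of $(u^n)^{(1)}$ are uniformly
bi-Lipschitz, so the set $\{t\le T,\ |x-Z^n(t)|<R\}$ is covered by the
unit tubes around a bounded number of $1$-trajectories. Lemma
\ref{lem energy} therefore bounds $\nabla v^n$ in
$L^2((0,T)\times B_R)$. Consequently, $v^n$ is locally bounded in
$L^{10/3}$.

Take $s\ge\max(4,2R)$. The corresponding function $p_s$ is bounded in
$L^{5/3}$. The harmonic function $q^n-p_s$ has bounded Hessian in $B_R$
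by \eqref{crude}. Its gradient at the origin is bounded by
\eqref{grad}, and its value there is $-\int p_s\varphi\,dy$, which is
also bounded. Thus $q^n$ is bounded in $L^{5/3}((0,T)\times B_R)$.

By the equation and the Aubin--Lions lemma, a subsequence of $v^n$
converges to a field $v$ strongly in $L^3((0,T)\times B_R)$, and weakly
in $L^2(B_R)$ uniformly in $t$, for every $R$. We may also assume that
$\nabla v^n$ and $q^n$ converge weakly. By Lemma \ref{lem trunc}\,(ii)
and \eqref{chain},
$$
v^n(0)\to u_0-c\quad\text{in }L^2_{\rm loc},\qquad c:=u_0^{(1)}(0).
$$
Hence the equations and the local energy inequality, including its
initial term, pass to the limit. That inequality and weak continuity
show that the initial value is attained strongly. So $v$ is a suitable
weak solution with initial value $u_0-c$. The bound on $[v(t)]_g$
follows by lower semicontinuity, and
$$
u(t,x)=v(t,x-ct)+c
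$$
solves \eqref{NS}.

With $T=T_1$ this proves (i). Under \eqref{decay} we use Step 1 and a
diagonal subsequence as $T\to\infty$. The decay of $\nabla u$ follows
from Lemma \ref{lem far}, which now applies for every $T$. This proves
(ii). \qed

\begin{thebibliography}{99}

\bibitem{BKO} A. Balakrishna, I. Kukavica, and W. S. O\.za\'nski,
\emph{A unified theory of existence of suitable weak solutions to the
3D incompressible Navier--Stokes equations for non-decaying initial
data}, arXiv:2510.17107.

\bibitem{BCT} Z. Bradshaw, M. Chernobai, and T.-P. Tsai, \emph{Global
Navier--Stokes flows in intermediate spaces}, arXiv:2310.15142.

\bibitem{BKT} Z. Bradshaw, I. Kukavica, and T.-P. Tsai, \emph{Existence
of global weak solutions to the Navier--Stokes equations in weighted
spaces}, Indiana Univ. Math. J. 71 (2022).

\bibitem{BT} Z. Bradshaw and T.-P. Tsai, \emph{Global existence,
regularity, and uniqueness of infinite energy solutions to the
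Navier--Stokes equations}, Comm. Partial Differential Equations 45
(2020).

\bibitem{CKN} L. Caffarelli, R. Kohn, and L. Nirenberg, \emph{Partial
regularity of suitable weak solutions of the Navier--Stokes equations},
Comm. Pure Appl. Math. 35 (1982).

\bibitem{Ca} C. P. Calder\'on, \emph{Existence of weak solutions for
the Navier--Stokes equations with initial data in $L^p$}, Trans. Amer.
Math. Soc. 318 (1990).

\bibitem{CW} D. Chae and J. Wolf, \emph{The Euler equations in a
critical case of the generalized Campanato space}, arXiv:1904.08676.

\bibitem{CK} D. Cobb and H. Koch, \emph{Unbounded Yudovich solutions of
the Euler equations}, arXiv:2410.05054.

\bibitem{ESS} L. Escauriaza, G. Seregin, and V. \v Sver\'ak,
\emph{$L_{3,\infty}$-solutions of Navier--Stokes equations and backward
uniqueness}, Russian Math. Surveys 58 (2003).

\bibitem{FL} P. G. Fern\'andez-Dalgo and P. G. Lemari\'e-Rieusset,
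\emph{Weak solutions for Navier--Stokes equations with initial data in
weighted $L^2$ spaces}, Arch. Ration. Mech. Anal. 237 (2020).

\bibitem{HS} M. Hieber and O. Sawada, \emph{The Navier--Stokes
equations in $\bR^n$ with linearly growing initial data}, Arch. Ration.
Mech. Anal. 175 (2005).

\bibitem{KS} N. Kikuchi and G. Seregin, \emph{Weak solutions to the
Cauchy problem for the Navier--Stokes equations satisfying the local
energy inequality}, Amer. Math. Soc. Transl. Ser. 2, 220 (2007).

\bibitem{KP} N. V. Krylov and E. Priola, \emph{Elliptic and parabolic
second-order PDEs with growing coefficients}, Comm. Partial
Differential Equations 35 (2010).

\bibitem{KT} H. Kwon and T.-P. Tsai, \emph{Global Navier--Stokes flows
for non-decaying initial data with slowly decaying oscillation}, Comm.
Math. Phys. 375 (2020).

\bibitem{LR} P. G. Lemari\'e-Rieusset, \emph{Recent developments in the
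Navier--Stokes problem}, Chapman \& Hall/CRC, 2002.

\bibitem{Le} J. Leray, \emph{Sur le mouvement d'un liquide visqueux
emplissant l'espace}, Acta Math. 63 (1934).

\bibitem{Li} F. Lin, \emph{A new proof of the
Caffarelli--Kohn--Nirenberg theorem}, Comm. Pure Appl. Math. 51 (1998).

\bibitem{MS} P. Maremonti and S. Shimizu, \emph{Global existence of
weak solutions to 3-D Navier--Stokes IBVP with non-decaying initial
data in exterior domains}, J. Differential Equations 269 (2020).

\bibitem{MT} R. McOwen and P. Topalov, \emph{The viscosity limit of
fluid flows with growth/decay conditions at infinity},
arXiv:2412.05715.

\bibitem{Se} J. Serrin, \emph{The initial value problem for the
Navier--Stokes equations}, in Nonlinear Problems, Univ. of Wisconsin
Press, 1963.

\bibitem{Va} A. Vasseur, \emph{Higher derivatives estimate for the 3D
Navier--Stokes equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire
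27 (2010).

\end{thebibliography}

\end{document}
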